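# The dynamical Manin–Mumford and Bogomolov conjectures for surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dynamical Manin–Mumford conjecture in characteristic zero, and the dynamical Bogomolov conjecture over $\overline{\mathbb Q}$, for every polarized endomorphism of a projective surface. A curve with infinitely many preperiodic points, or with an infinite sequence of points whose canonical heights tend to zero, is preperiodic unless it is the image of a torsion coset under an equivariant finite map from an abelian surface.

## 1. Introduction

An endomorphism $f$ of a projective variety $X$ is *polarized* if $f^*L\simeq L^{q}$ for an ample line bundle $L$ and an integer $q\ge2$. Such a map has canonical heights and canonical measures. Guo's integration formula [Guo] computes the masses of these measures in families, motivated by their use in problems of Manin–Mumford and Bogomolov type. We settle the basic problem of this type in dimension two.

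Zhang [Zh1] conjectured that a subvariety with a Zariski dense set of preperiodic points, or of points of arbitrarily small height, is preperiodic. Ghioca, Tucker and Zhang [GTZ] found counterexamples coming from complex multiplication. Ghioca and Tucker [GT] proposed a corrected statement. For curves on a surface it is the equivalence of (1) and (3) below.

The best previous results are these.

- The group case is due to Raynaud, Hindry, Ullmo, Zhang and David–Philippon [Ra, Hi, Ul, Zh2, DP].
- Ghioca, Nguyen and Ye [GNY1, GNY2] proved both conjectures for split maps of $(\mathbb P^1)^n$. Ji and Yap [JY] give uniform versions.
- Dujardin, Favre and Ruggiero [DFR] proved the Manin–Mumford statement for regular polynomial maps of $\mathbb A^2$ and curves avoiding superattracting orbits at infinity.
- Gauthier and Taflin [GaT] proved sparsity and uniformity results in families. Gauthier and Y. Zhang [GaZ] treat Hénon maps, which are not polarized.

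To my knowledge, both conjectures were open for $\mathbb P^2$.

**Theorem A.** *Let $f$ be a polarized endomorphism of a normal projective surface $X$ over an algebraically closed field $k$ of characteristic zero. For an irreducible curve $Z\subset X$ the following are equivalent.*

1. *$Z$ contains infinitely many preperiodic points.*
2. *Either $Z$ is preperiodic, or there are an abelian surface $A$, an isogeny $\varphi$ of $A$, an integer $m\geq1$ and a finite morphism $\varpi:A\to X$ such that $\varpi\varphi=f^m\varpi$ and $Z$ is the image of a torsion translate of an elliptic curve.*
3. *$Z$ is preperiodic under a polarized endomorphism commuting with an iterate of $f$.*

*If $k=\overline{\mathbb Q}$, they are also equivalent to:*

4. *$Z$ contains an infinite sequence of distinct points whose canonical heights tend to $0$.*

By normalization, (1), (2) and (4) remain equivalent for non-normal $X$.

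In particular, **Zhang's original conjectures hold for every non-Lattès endomorphism of $\mathbb P^2$ of degree at least two.** This includes all regular polynomial maps, because a polarized isogeny has no totally invariant curve.

A *web* is a finite union $\mathcal W\subset\mathbb P(TX_{\rm reg})$ of irreducible algebraic surfaces dominating $X$. It is *invariant* if $Df(\mathcal W_x)=\mathcal W_{f(x)}$ for general $x$. The proof also gives the following.

**Theorem B.** *If $f$ has infinitely many preperiodic curves of bounded geometric genus, for instance infinitely many periodic curves, then $f$ has an invariant web.*

**Method.** The curves $f^n(Z)$ have height zero and bounded genus. Height zero implies that their averages have a limit dominated by a totally invariant current (§3). Bounded genus implies that this limit contains a family of discs. Rescaling along typical backward orbits turns the discs into polynomial curves, which produce an invariant web (§§4–5). The classification of invariant foliations then reduces Theorem A to known cases (§6).

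The proof adapts several earlier ideas: the Picard–Manin space [BFJ], the subdivision method of Dujardin and Dinh [Du, Di], and the rescaling of Berteloot and Dupont [BD]. Lemma 4.2 is an auxiliary polynomial argument whose role resembles that of local rigidity in [JX]. The proof is ineffective and is restricted to surfaces.

## 2. Setting and quoted results

We take $L$ very ample, so $X\subset\mathbb P^N$. Let $\omega$ be the Fubini–Study form, normalized so that a line has area $1$. Choose a finitely generated field of definition $K\ni\sqrt{-1}$, which is a number field in case (4). The letters $c,C$ denote positive constants.

### Heights

Give $K$ the product formula structure attached by Moriwaki [Mo] to an ample polarization. For a number field this is the usual structure. Northcott's theorem holds. The archimedean places form a set $\Omega_\infty$, of finite positive measure, of embeddings $\tau:K\to\mathbb C$.

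At each place $L$ has a canonical metric making $f^*L\simeq L^q$ an isometry. The resulting height $\hat h\ge0$ vanishes exactly at preperiodic points. These points are defined over $\overline K$, and are dense in every preperiodic subvariety [Fa].

Call a curve *small* if it contains an infinite sequence of distinct points with $\hat h\to0$. A small curve has height zero [Mo].

We use adelic normed $K$-vector spaces [CM1]. Their degree is
$$\deg V=-\int\log\|s_1\wedge\dots\wedge s_r\|_v\,dv$$
for any basis $(s_i)$. The minimal slope $\mu_{\min}(V)$ is the infimum of $\deg/\dim$ over nonzero quotients. When the archimedean norms are Hermitian, degrees are additive, Harder–Narasimhan filtrations exist, and [CM1, Cor. 5.6.2] gives
$$\mu_{\min}(V_1\otimes\dots\otimes V_m)\ge\sum_i\big(\mu_{\min}(V_i)-C\log\dim V_i\big).\tag{2.1}$$

At a place $\tau$, let $T$ be the curvature of the canonical metric and put $\mu=T^2/(L^2)$. Then $T$ has continuous potentials, $f^*T=qT$, and $f^*\mu=q^2\mu$.

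**Equidistribution** [CM2]. For a sequence of distinct $K$-irreducible curves $Z_n$ of height zero, $T\wedge[Z_n]/\deg Z_n\to\mu$ weakly, after integration over any measurable set of places $\tau$. Likewise, take a semipositively metrized ample line bundle of height zero on a curve. Galois orbits of distinct points with heights tending to zero converge, in the same sense, to its normalized curvature.

### Complex dynamics

The measure $\mu$ is mixing, integrates quasi-plurisubharmonic functions, and charges no proper analytic set. Its Lyapunov exponents satisfy $\chi_1\ge\chi_2>0$. Preimages of every point outside a countable union of curves equidistribute to $\mu$. For these facts, apply [Gu, DNT] to a resolution of $X$. Consequently:

**(U)** A finite measure $\kappa$ that charges no curve and satisfies $f^*\kappa=q^2\kappa$ is a multiple of $\mu$.

Let $\hat\mu$ be the natural extension of $\mu$ to orbits $\hat x=(x_n)_{n\in\mathbb Z}$. Write $\hat x_{-n}$ for the shifted orbit.

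**Normal forms** [BDM]; see also [KS]. For almost every $\hat x$ there is a holomorphic map $\sigma_{\hat x}:\mathbb C^2\to X$, depending measurably on $\hat x$, with $\sigma_{\hat x}(0)=x_0$. It is locally biholomorphic at $0$, and
$$f^n\circ\sigma_{\hat x_{-n}}\circ R_n=\sigma_{\hat x}.\tag{2.2}$$
The automorphisms $R_n$ have the following form.

- If $\chi_1=\chi_2$, then $R_n$ is linear and both singular values are $\approx e^{-n\chi_1}$.
- If $\chi_1>\chi_2$, then $R_n(z,w)=(a_nz,\ b_nw+c_nz^s)$, where $|a_n|\approx e^{-n\chi_2}$, $|b_n|\approx e^{-n\chi_1}$ and $|c_n|\lesssim e^{-n\chi_1}$. Moreover $c_n=0$ unless $s=\chi_1/\chi_2$ is an integer.

These estimates hold up to a factor $C(\hat x)e^{\epsilon n}$, with $\epsilon>0$ fixed as small as we wish. The cited theorem concerns bundles of contractions. It applies to inverse branches on $X$ because the logarithm of the distance to the singular and critical loci is $\mu$-integrable. Formula (2.2) extends the local coordinates to $\mathbb C^2$.

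**Rank one.** The part of a positive closed $(1,1)$-current that is singular with respect to Lebesgue measure has rank one almost everywhere for its trace measure. This is De Philippis–Rindler's theorem [DPR, Thm. 1.1] for the operator $d$. Indeed, if $\eta\wedge\alpha=0$ for a real covector $\eta\neq0$ and a real $(1,1)$-form $\alpha$, then $\alpha$ is a multiple of $i\eta^{1,0}\wedge\eta^{0,1}$.

**Standing assumption for §§3–5.** The set $\mathscr Z$ is an infinite set of $K$-irreducible curves, stable under $f$, whose geometric components are small and have bounded geometric genus.

## 3. A totally invariant current

Give $H_D=H^0(X,DL)$ the supremum norms. When Hermitian norms are needed, we use ones lying between the supremum norm and $2\dim H_D$ times it. This changes slopes by $O(\log D)$.

**Lemma 3.1.**

(a) *We have $\mu_{\min}(H_D)\ge-o(D)$.*

(b) *Let $W$ be a subspace of $H_D$, or the quotient of $H_D$ by the sections vanishing on some $Z\in\mathscr Z$. If $r=\dim W$, then $\deg W\le Cr\log r$.*

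(c) *The set $\mathscr Z$ contains finitely many curves of each degree.*

*Proof.* (a) For fixed $j$, the section ring is finite over the subring generated by the pullbacks of the coordinates under $f^j$. These pullbacks have the same norms as the coordinates. Thus $H_D$ is spanned by sections with $\int\log\|s\|_v\,dv\le CD/q^j+O_j(1)$. Apply Hadamard's inequality to any quotient.

(b) Take a basis $(s_i)$ and points $x_l$ of arbitrarily small height with $\det(s_i(x_l))\ne0$. The product formula and Hadamard's inequality give
$$\deg W\le D\sum_l\hat h(x_l)+Cr\log r.$$

(c) A curve of degree $D$ is determined by the subspace of $H_D$ vanishing on it. By (b), this subspace has bounded Plücker height. Apply Northcott's theorem. ∎

### Linear systems with norms

A *system* of degree $D$ is a Hermitian adelic space $V$ with a nonzero linear map $\iota:V\to H_D$ such that $\|\iota s\|_{\sup,v}\le\|s\|_v$ at every place. Define
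$$\operatorname{def}V=\frac{\max(0,-\mu_{\min}V)+\log\dim V+1}{D},$$
$$u_V(x)=\frac1D\log\sup_{\|s\|_\tau\le1}\|\iota s(x)\|,\qquad
\nu_V(E)=\frac1D\min_s\operatorname{ord}_E(\iota s).$$
The function $u_V\le0$ depends on $\tau$ and is $T$-plurisubharmonic. The variable $E$ ranges over the countably many prime divisors on birational $K$-models of $X$. For fixed $E$, the numbers $\nu_V(E)$ are bounded independently of $V$, as one sees by intersecting with an ample class.

We use three operations.

**Convex combinations.** For rational $t_i\ge0$ with sum $1$, take $\bigotimes V_i^{\otimes t_iD/D_i}$, with $D$ sufficiently divisible, and multiply sections. The functions $u$ and $\nu$ combine with weights $t_i$. By (2.1), the defect is at most $C\max\operatorname{def}V_i$.

**Sums.** Take the direct sum of $r$ systems of equal degree $D$, and multiply its archimedean norms by $\sqrt r$. Then $u\le\max u_{V_i}$ and $\nu=\min\nu_{V_i}$. The defect is at most $C\max\operatorname{def}V_i+C(\log r)/D$.

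**Norms.** If $q\mid D$, the norm under $f$ is a homogeneous polynomial map $H_D\to H_{qD}$ of degree $q^2$. Its full polarization makes $V^{\otimes q^2}$ a system $NV$, after multiplying the archimedean norms by $(q^2)!$. We have
$$\operatorname{def}NV\le C\operatorname{def}V,\qquad \nu_{NV}=q^{-1}f_*\nu_V,\qquad u_{NV}=q^{-1}f_*u_V+O(1/D).$$
For the last formula, evaluation at $x$ is the symmetrized product of the evaluations at its $q^2$ preimages. Its norm is comparable to the product of their norms, with constants depending only on $q$.

**Lemma 3.2.** *Let $W=\iota V$ and $r=\dim W$. There is a function $\Delta\ge0$ on $\Omega_\infty$ with $\int\Delta\le C\operatorname{def}V$ and the following properties.*

(a) *$\sup u_V\ge-\Delta(\tau)$.*

(b) *If $\Delta(\tau)\le\eta^2$ and $\log r\le\eta^2D$, then $W\otimes_\tau\mathbb C$ has a subspace of codimension at most $2\eta r$ whose elements satisfy*
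$$\|s(x)\|\le e^{D(\eta+u_V(x))}\|s\|_{\sup}\quad\text{for all }x.$$

*Proof.* On $W$, the quotient norm from $V$ dominates the supremum norm. Let $Dr\Delta(v)\ge0$ be the logarithm of the ratio of their determinant norms. Its integral over all places is the difference of the two degrees. Lemma 3.1(b) gives the bound on $\int\Delta$.

The supremum norm is at most $e^{D\sup u_V}$ times the quotient norm. This proves (a).

For (b), choose a Hermitian norm below the supremum norm and within a factor $\sqrt r$ of it. Diagonalize the quotient norm with respect to this norm. The logarithms of the $r$ ratios are nonnegative and have sum at most $2\eta^2Dr$. At most $2\eta r$ of them exceed $\eta D$. Take the span of the other basis vectors. ∎

**Lemma 3.3.** *There are systems $V_i$ with $\operatorname{def}V_i\to0$, and convex combinations $Y_i$ of the cycles $Z/\deg Z$ for $Z\in\mathscr Z$, such that:*

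(a) *$\nu_{V_i}\to\nu$ pointwise, $\nu$ vanishes on the curves of $X$, and $f_*\nu=q\nu$.*

(b) *For almost every $\tau$, $u_{V_i}\to u$ in $L^1$, where $u\le 0$ is $T$-plurisubharmonic and $f_*u-qu$ is constant.*

(c) *For almost every $\tau$, $T+dd^cu_{V_i}\ge[Y_i]/2q$ and $T\wedge[Y_i]\to\mu$.*

*Proof.* Enumerate $\mathscr Z$ as $(Z_n)$, and put $D=2q\deg Z_n$. Then $D\to\infty$. Let $I\subset H_D$ be the sections vanishing on $Z_n$. By Lemma 3.1, $\deg I\ge-o(D^3)$, and every subspace of $I$ has degree at most $O(D^2\log D)$.

Let $V'_n$ be the largest Harder–Narasimhan subspace of $I$ with minimal slope at least $-\epsilon_nD$. Then
$$\deg I\le O(D^2\log D)-\epsilon_nD\dim(I/V_n').$$
If $\epsilon_n\to0$ slowly enough, we obtain $\dim(I/V'_n)=o(D^2)$.

Fix a curve $E\subset X$. Choose $k=o(D)$ with $\dim H_k>\dim(I/V_n')$. For large $n$, some $s\in H_{D-k}$ vanishes on $Z_n$ but not on $E$. The space $sH_k$ meets $V'_n$ nontrivially. So $V_n'$ is a system, $\operatorname{def}V_n'\to0$, and $\nu_{V'_n}(E)\to0$.

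Let $V_n$ be the equally weighted convex combination of $N^jV'_n$ for $0\le j<l(n)$. Let $Y_n$ be the same combination of the cycles $f^j(Z_n)/\deg f^j(Z_n)$. The inequality in (c) holds by construction.

Let $l(n)\to\infty$ sufficiently slowly. Then the defects tend to zero, the orders along each curve of $X$ tend to zero, and the degrees of all curves in $Y_n$ tend to infinity. Pass to a subsequence on which $\nu_{V_n}$ converges pointwise and the defects are summable. Telescoping gives (a). It also shows that every limit of $T+dd^cu_{V_n}$ is fixed by $q^{-1}f_*$.

By Lemma 3.2(a), $(u_{V_n})$ is relatively compact in $L^1$ for almost every $\tau$. Pair $u_{V_n}\omega^2$ and $T\wedge[Y_n]$ with a countable dense set of continuous functions on $\mathbb P^N(\mathbb C)$. This gives countably many pointwise bounded sequences of functions of $\tau$. Each is bounded in a suitable weighted $L^2$ space.

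By weak compactness and Mazur's lemma, all these sequences converge almost everywhere after replacing $V_n,Y_n$ by rational convex combinations of later terms. Equidistribution identifies the limit in (c). The other properties are preserved. ∎

For a smooth model $X'\to X$, write $\nu_{X'}=\sum_{E\subset X'}\nu(E)E$. Put $\nu^j=\inf_{i\ge j}\nu_{V_i}$ and
$$M_k=L-\min_{j\le i\le k}\nu_{V_i}.$$
On a suitable model, $M_k$ is the normalized moving part of a sum of powers of $V_j,\dots,V_k$. It is therefore nef.

**Lemma 3.4.** *We have $f^*\nu=q\nu$. Given $j$ and $t>0$, there are $k$, $X'$ and $\delta\in(0,1)$ such that*
$$M'=(1+t)L-(1-\delta)\nu^j_{X'}$$
*is nef and $M'^2\le(tL+M_k)^2+t^3$.*

*Proof.* Let $\mathcal H$ be the Hilbert space of functions $\alpha$ on exceptional divisors over $X$ with
$$\|\alpha\|^2=\sup_{X'}(-\alpha_{X'}^2)<\infty.$$
Since $f$ is finite, it acts on $\mathcal H$. The projection formula gives $\|f^*\alpha\|=q\|\alpha\|$ and shows that $f_*$ is adjoint to $f^*$; see [BFJ].

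Write $L-M_k=\beta_k+\alpha_k$. Here $\beta_k$ is the numerical pullback of a Weil divisor on $X$, and $\alpha_k$ is exceptional. The two are orthogonal. The divisors on $X$ defining $\beta_k$ have bounded support and tend to zero.

For $l>k$, the divisor $M_l-M_k$ is effective. Hence $M_k^2$ increases with $k$, is bounded by $L^2$, and
$$M_l^2-M_k^2=2M_l(M_l-M_k)-(M_l-M_k)^2\ge\|\alpha_l-\alpha_k\|^2-o(1).$$
Thus $\alpha_k\to\nu^j$ in $\mathcal H$, and
$$\lim_k(tL+M_k)^2=(1+t)^2L^2-\|\nu^j\|^2=\inf_{X'}\big((1+t)L-\nu^j_{X'}\big)^2.$$
Each $L-\nu^j_{X'}$ is nef, being a limit of pushforwards of the $M_k$. This proves the second assertion.

Nefness also gives $\|\nu^j\|^2\le L^2$. Since $\nu^j\to\nu$ pointwise, $\nu\in\mathcal H$. Finally,
$$\|f^*\nu-q\nu\|^2=2q^2\|\nu\|^2-2q\langle\nu,f_*\nu\rangle=0.\qquad∎$$

**Proposition 3.5.** *For almost every $\tau$, we have $u\circ f=qu$.*

*Proof.* Fix a small rational $t>0$. Take any $j$ such that $\operatorname{def}V_i\le t^7$ for $i\ge j$, and apply Lemma 3.4. Let $V'$ be the sum of powers of $V_j,\dots,V_k$, taken in a large common degree $D_0$.

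Let $D$ run through large factorials. The system $V'^{\otimes D/D_0}\otimes H_{tD}$ has defect $O(t^7)$. Its image $W$ is contained in
$$W'=H^0(X',\lfloor DM'\rfloor).$$
It contains a power of the birational linear system $\iota V'\cdot H_{tD_0}$. Therefore
$$\dim W\ge\tfrac12D^2(tL+M_k)^2-o(D^2).$$
Since $M'$ is nef, $W$ has codimension $O(t^3D^2)$ in $W'$.

Apply Lemma 3.2 with $\eta=t^3$. By Fatou's lemma, outside a set of $\tau$ of measure $O(t)$, its conclusion holds for infinitely many $D$. For such $\tau$ and $D$, there is a subspace $W''\subset W'\otimes\mathbb C$, of codimension $O(t^3D^2)$, on which
$$\frac1D\log\frac{\|s(x)\|}{\|s\|_{\sup}}\le2t^3+\sup_{l\ge j}u_{V_l}(x).\tag{3.1}$$

We have $q^{-1}f^*\nu_{V_i}\to\nu\ge\nu^j$. Hence, for all large $i$, $q^{-1}f^*\nu_{V_i}\ge(1-\delta)\nu^j$ on $X'$. Fix such an $i$, and take $D$ divisible by $qD_i$. Let $s_0\ne0$ be the image of a unit vector of $V_i\otimes\mathbb C$. Then
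$$(f^*s_0)^{D/qD_i}\,(H_{tD}\otimes\mathbb C)\subset W'\otimes\mathbb C.$$
The left side has dimension at least $ct^2D^2$. It therefore contains a nonzero element $(f^*s_0)^{D/qD_i}s_1$ of $W''$. Normalize $\|s_1\|_{\sup}=1$.

By compactness of normalized $T$-plurisubharmonic functions, $D^{-1}\log\|s_1\|$ has $L^1$ norm at most $C_\tau t$. So (3.1) gives
$$\int_X\Big(\frac{\log\|s_0\|\circ f}{qD_i}-\sup_{l\ge j}u_{V_l}\Big)^+\omega^2\le C_\tau t.$$

The average of $D_i^{-1}\log\|s_0\|$ over the unit sphere is $u_{V_i}+O(\operatorname{def}V_i)$. Average the inequality and let $i\to\infty$. We get the same bound with $q^{-1}u\circ f$ as the first term.

This bound persists if $j$ is replaced by a fixed smaller index. Letting $t\to0$ gives, for almost every $\tau$,
$$q^{-1}u\circ f\le\limsup_l u_{V_l}\le u$$
almost everywhere on $X$.

Write $f_*u=qu+b$. Integration against $\mu$ gives $b=(q^2-q)\int u\,d\mu\le0$. The nonnegative function $qu-u\circ f$ has pushforward $qb$. Hence it vanishes. ∎

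Fix a place $\tau$ where these conclusions hold, and put $\Theta=2q(T+dd^cu)$. Pass to a subsequence with $[Y_i]\to S$. Then
$$f^*\Theta=q\Theta,\qquad 0\le S\le\Theta,\qquad S\wedge T=\mu.\tag{3.2}$$
Sections 4 and 5 take place over $\mathbb C$.

## 4. Inverse branches and invariant directions

Call a compact set of orbits *regular* if $\hat x\mapsto\sigma_{\hat x}$ is continuous on it. By Lusin's theorem, regular sets exhaust $\hat\mu$.

We can therefore fix a ball $B\Subset X_{\rm reg}$ and a set $P_0$ of positive measure with the following property. For $\hat x\in P_0$, the map $\sigma_{\hat x}$ sends a bounded neighbourhood of $0$ biholomorphically onto $B$.

A *branch of order $n$* is a holomorphic map $g:B\to X$ with $f^ng=\mathrm{id}$. Distinct branches of order $n$ have disjoint images, each of measure $q^{-2n}\mu(B)$. Each $\hat x\in P_0$ determines branches
$$g_n=\sigma_{\hat x_{-n}}R_n\sigma_{\hat x}^{-1}.$$

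**Lemma 4.1.**

(a) *Take a regular set $P$ of positive measure and countably many bounded Borel functions $\rho$. There are $\hat x\in P_0$ and a sequence $n\to\infty$ along which $\hat x_{-n}$ converges within $P$ and, for each $\rho$, $\rho\circ g_n-\rho(x_{-n})\to0$ $\mu$-almost everywhere on $B$.*

(b) *Suppose $U'$ is open, $\rho\ge0$ is bounded and Borel, and $\int_{U'}\rho\,d\mu>0$. For all large $n$, at least $cq^{2n}$ branches of order $n$ satisfy $g(B)\subset U'$ and $\int_B\rho\circ g\,d\mu\ge c$.*

*Proof.* The diameter of $g_n(B)$ tends to zero in measure on $P_0$. So for continuous $\rho$,
$$\int_{P_0}\int_B|\rho\circ g_n-\rho(x_{-n})|\,d\mu\,d\hat\mu\to0.\tag{4.1}$$
A given branch equals $g_n$ on a set of orbits of measure at most $q^{-2n}$. Hence
$$\int_{P_0}\int_B|\rho\circ g_n|\,d\mu\,d\hat\mu\le\|\rho\|_{L^1(\mu)}.$$
Thus (4.1) extends to bounded Borel functions.

By mixing, $\{\hat x\in P_0:\hat x_{-n}\in P\}$ has measure tending to $\hat\mu(P_0)\hat\mu(P)$. Taking subsequences gives (a). For (b), choose $P$ over a compact subset of $U'$ on which $\rho$ has a positive lower bound, and count branches. ∎

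**Lemma 4.2 (algebraicity).** *Let $\zeta$ and $\zeta'$ be holomorphic line fields on a ball $U\subset X_{\rm reg}$ and on $B$, respectively. Let $U'\Subset U$. Suppose that, for infinitely many $n$, at least $cq^{2n}$ branches $g:B\to U'$ of order $n$ satisfy $g^*\zeta=\zeta'$. Then both fields are tangent to an invariant web.*

*Proof.* Shrink $U$ slightly, and choose nonvanishing vector fields $v,v'$ generating $\zeta,\zeta'$. Take
$$s\in H^0(\mathbb P^N,\operatorname{Sym}^D\Omega^1\otimes\mathcal O(3D))$$
with $s(v')\not\equiv0$. Put $s_n=(f^{n*}s)(v)$, a section of $3Dq^nL$ on $U$.

Since $Df$ is bounded, $\|s_n\|\le C_sC^{nD}$. Fix $b\in B$ with $s(v'(b))\neq0$. Cauchy's estimate bounds $Dg(b)$ for the given branches. Hence $\sup_{U'}\|s_n\|\ge c_s$.

The $T$-plurisubharmonic functions $(3Dq^n)^{-1}\log\|s_n\|$ are therefore at most $o(1)$ on $U$, and have supremum at least $-o(1)$ on $U'$. For large $n$ in our sequence, they are bounded in $L^1_{\rm loc}(U)$ independently of $s$ and $D$.

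The forms $q^{-n}f^{n*}\omega$ have uniformly bounded local potentials. The Chern–Levine–Nirenberg inequality gives
$$\int_{U'}[s_n=0]\wedge f^{n*}\omega\le CDq^{2n}.$$
Each of our branches contributes $\int_B[s(v')=0]\wedge\omega$ to this integral. By Lelong's inequality, $s(v')$ vanishes to order at most $CD$ at the centre of $B$.

If the graph of $\zeta'$ were Zariski dense in $\mathbb P(TX_{\rm reg})$, the sections $s(v')$ would form a space of dimension at least $cD^3$. Some nonzero one would then vanish to order at least $cD^{3/2}$. This is a contradiction.

So the Zariski closures $\Sigma,\Sigma'$ of the two graphs are surfaces, and $Df^n(\Sigma)=\Sigma'$ for infinitely many $n$. Thus $\Sigma'$ is periodic. Its cycle is an invariant web. This web contains $\Sigma$, since $Df$ is bijective on general fibres of $\mathbb P(TX)$. ∎

By Lemma 4.1(b) and the pigeonhole principle, we obtain:

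**(W)** A nonempty finite set of holomorphic line fields on $B$, stable under pullback by all branches $B\to B$, is tangent to an invariant web.

**Lemma 4.3.** *Let $m_x$ be a measurable family of probability measures on $\mathbb P(T_xX)$ with $Df_*m_x=m_{f(x)}$ for $\mu$-almost every $x$.*

(a) *If $m_x$ is almost surely atomic but not a Dirac mass, there is an invariant web $\mathcal W$ with $m_x(\mathcal W_x)>0$ on a set of positive measure.*

(b) *If $m_x$ is almost surely non-atomic, there is an invariant web with at least two directions at a general point.*

*Proof.* By ergodicity, the largest mass $b<1$ of an atom is almost surely constant. Choose a regular set on which $m_{x_0}$ is continuous and has this value of $b$. Apply Lemma 4.1(a) to the integrals of countably many test functions against $m_x$.

Use $\sigma_{\hat x}$ as a coordinate on $B$. Invariance gives
$$m_y=(DR_n(y)^{-1})_*m_y^{(n)},$$
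where, for almost every $y$, the measures $m_y^{(n)}$ converge to a single measure $m_*$ on $\mathbb P^1$. Its largest atom has mass $b$.

After scaling and taking a subsequence, $DR_n(y)^{-1}$ converges to a nonzero matrix $Q$ independent of $y$. This is clear when $R_n$ is linear. Otherwise $b_nDR_n^{-1}\to\operatorname{diag}(0,1)$. There are two possibilities.

- If $Q$ is invertible, then $m_y=Q_*m_*$ is constant almost everywhere on $B$.
- If $Q$ has rank one, then $m_y(\{\operatorname{im}Q\})\ge1-b$ almost everywhere on $B$.

(a) In both cases some holomorphic line field $\zeta$ satisfies $m_y(\{\zeta(y)\})\ge\min(b,1-b)$ almost everywhere on $B$. Distinct holomorphic fields agree only on a $\mu$-null set. So the set of such fields is finite. It is stable under branches, and (W) applies.

(b) Here $Q$ must be invertible, so $m_y=m$ is constant. The stabilizer of $m$ in $\mathrm{PGL}_2(\mathbb C)$ is compact, by the same rank-one limit argument. We may assume that it lies in $\mathrm{PSU}(2)\simeq\mathrm{SO}(3)$. For each branch $g:B\to B$, it contains $[Dg(y)]$ for all $y\in B\cap\operatorname{supp}\mu$.

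Suppose all these matrices lie in a proper closed subgroup of $\mathrm{PSU}(2)$. Such a subgroup preserves a finite set of at least two directions. Every branch permutes the corresponding constant fields, because agreement on a set of positive $\mu$-measure implies equality. Then (W) finishes the proof.

We may thus assume that $m_x$ is almost surely a round measure. Let $H_x\subset T_xX$ be the real span of the limiting secant directions of $\operatorname{supp}\mu$ at $x$. This is a measurable invariant field of nonzero subspaces, so its dimension is almost surely constant.

Suppose $H_x$ is proper. It determines a complex line or, if it is a totally real plane, a circle in $\mathbb P(T_xX)$. Using the round metric, we obtain an invariant pair of antipodal points. Replace $m_x$ by the uniform measure on their equator. The preceding case then applies.

Finally suppose $H_x=T_xX$. At almost every point, the differential of the holomorphic map $[Dg]$ takes values in a tangent space of $\mathrm{PSU}(2)$. That space is totally real, so the differential vanishes. Hence $[Dg]$ is constant. Equality of mixed partial derivatives shows that $g$ is affine. Thus $g$ is a similarity of $\mathbb C^2$.

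Write $\sigma=\sigma_{\hat x}$. For a branch of order $n$, analytic continuation gives $f^n\sigma g=\sigma$ on $\mathbb C^2$.

Let $\Gamma$ be the group of complex similarities $\gamma$ with $\sigma\gamma=\sigma$. It is discrete, since $\sigma$ is injective near $0$. It contains no contraction, since $\sigma$ is nonconstant. By Bieberbach's theorem, this discrete group of isometries is virtually abelian.

For branches $g,g':B\to B$, the identity $f^n\sigma g=\sigma$ gives
$$g^{-1}\Gamma g\subset\Gamma,\qquad (gg')^{-1}g'g\in\Gamma.$$
Suppose the $[Dg]$ generated a dense subgroup of $\mathrm{PSU}(2)$. The closure of the image of $\Gamma$ would be normal and virtually abelian, hence trivial. The $[Dg]$ would then commute, which is absurd. So they lie in a proper closed subgroup, and we are done. ∎

## 5. From curves to webs

A *woven current* on an open set is an average $\int[W]\,d\lambda(W)$ of analytic curves in that set.

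**Lemma 5.1.** *On some bidisc $U\subset X_{\rm reg}$ there is a current*
$$\Lambda=\int[w=h(z)]\,d\lambda(h)\le S$$
*with $\Lambda\wedge T\ne0$. The measure $\lambda$ is finite, the functions $h$ are uniformly bounded, and their graphs are limits of graphs contained in curves of $\mathscr Z$.*

*Proof.* Choose two linear projections $z,w:X\dashrightarrow\mathbb P^1$ giving coordinates on an open set of positive $\mu$-measure. Cut the coordinate planes into squares of side $r$.

Let $Y$ be a geometric component of a curve of $\mathscr Z$, of degree $d$. If $z$ is nonconstant on its normalization, the total ramification of $z$ is $O(d)$, by Riemann–Hurwitz and the genus bound.

Call a component over a square *good* if it has degree one and $\omega$-area at most $1/2$. A component of degree $k\ge2$ has ramification at least $k/2$. At most $2d$ components have area greater than $1/2$. So the components that are not good have total degree $O(d)$, and total $z$-area $O(dr^2)$. The same holds for $w$.

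Call a product of two squares a cube. Discard the components of $Y$ in each cube that lie in no good component for either projection. Their total Euclidean area is $O(dr^2)$.

Let $G$ be a local potential of $T$. On each cube, subtract a constant from $G$ and integrate by parts against a cutoff with second derivatives $O(r^{-2})$. The discarded curves then have total $T$-mass
$$O\big(d\cdot\operatorname{osc}(G,r)\big)$$
in the concentric cubes of half the size.

By translating the grid, we can make these smaller open cubes carry $\mu$-mass at least $c$, independently of $r$. Fix $r$ small. Since $T\wedge[Y_i]\to\mu$, the good components carry $T$-mass bounded below. After taking a subsequence, this holds for one smaller cube and one projection, say $z$.

Holomorphic discs in $\mathbb P^N$ of area at most $1/2$ form a normal family. Indeed, a nonconstant entire curve has area at least $1$, so Brody rescaling cannot produce one. By equicontinuity, we can pass to a smaller disc in the $z$-plane and to graphs that stay in the cube over it, keeping the $T$-mass bounded below.

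The weights of these graphs in $Y_i$ have bounded sum, by the area bound. Take a weak limit. Its $T$-mass is positive because $G$ is continuous. ∎

Given $\sigma:\mathbb C^2\to X$, call an irreducible curve $W\subset\mathbb C^2$ a *limit curve* if the following holds near all but finitely many of its points: a positive multiple of $[W]$ is a weak limit of effective divisors that $\sigma$ maps into curves of $\mathscr Z$.

**Lemma 5.2.** *For some $\sigma=\sigma_{\hat x}$ there is a nonzero current*
$$\Lambda'=\int_{\mathcal V}[W]\,d\lambda'(W)\le\sigma^*\Theta$$
*on $\mathbb C^2$, with $\Lambda'\wedge\sigma^*T\le\sigma^*\mu$, such that:*

- *$\mathcal V$ is a positive-dimensional irreducible variety of vertical lines, or of graphs of polynomials of bounded degree;*
- *$\lambda'$ is finite and charges no proper subvariety of $\mathcal V$;*
- *almost every $W$ is a limit curve with $\sigma^*T\wedge[W]\ne0$.*

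*Proof.* By (3.2), $\Lambda\wedge T=\rho\mu$ with $0\le\rho\le1$. Apply Lemma 4.1(a), with $P$ over a compact subset of $U$ on which $\rho\ge c$. Put $\gamma_n=\sigma_{\hat x_{-n}}R_n$. On any fixed ball in $\mathbb C^2$, for large $n$ in our sequence,
$$\Lambda_n:=q^n\gamma_n^*\Lambda\le\sigma^*\Theta,\qquad
\Lambda_n\wedge\sigma^*T=(\rho\circ\gamma_n)\,\sigma^*\mu.$$
The second measure has mass bounded below on a fixed bounded set.

Let $\mathcal P$ be the span of $w$ and the $z^i$ with $0\le i\le\chi_1/\chi_2$. Composition with $R_n$ preserves $\mathcal P$.

The functions $(w-h(z))\circ\sigma_{\hat x_{-n}}$ are uniformly bounded near $0$, and their differentials at $0$ are bounded below. Write each as $p+e$, where $p$ consists of its Taylor terms in $\mathcal P$. The linear part of $p\circ R_n$ has norm $\gtrsim e^{-n\chi_1}$.

Every monomial $z^iw^j$ in $e$ satisfies $i\chi_2+j\chi_1\ge\chi_1+\delta$, for a fixed $\delta>0$. Therefore
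$$\frac{e\circ R_n}{\|p\circ R_n\|}\to0$$
locally uniformly on $\mathbb C^2$, and uniformly in $h$.

Push $q^n\lambda$ forward by $h\mapsto[p\circ R_n]\in\mathbb P(\mathcal P)$. These measures have bounded mass on compact subsets of $\mathbb P(\mathcal P)\setminus\{[1]\}$. Indeed, the corresponding curves have area bounded below in a fixed ball, and $\Lambda_n\le\sigma^*\Theta$. Curves with parameters sufficiently close to $[1]$ miss any prescribed ball.

A subsequence of $\Lambda_n$ thus converges to an average of divisors of elements of $\mathcal P$. Its wedge product with $\sigma^*T$ is nonzero and at most $\sigma^*\mu$. The components of these divisors are limit curves, and are vertical lines or polynomial graphs.

Keep only the components of positive $T$-mass. The resulting measure has no atoms, because $\sigma^*\mu$ charges no curve. Choose an irreducible variety $\mathcal V$ of least dimension with positive measure, and restrict to a compact subset of $\mathcal V$ of positive measure. ∎

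**Proposition 5.3.** *At least one of the following holds.*

(α) *There is an invariant web tangent to $\sigma(W)$ for uncountably many limit curves $W$ with $\sigma^*T\wedge[W]\ne0$.*

(β) *There is an invariant web with at least two directions at a general point.*

*Proof.* Choose a finite morphism $\theta:X\to\mathbb P^2$. Smooth $\theta_*\Theta$ by averaging over automorphisms close to the identity, and pull the result back to $X$. We get smooth positive forms $\Theta_\epsilon$ for which $\int\Theta\wedge\Theta_\epsilon$ is independent of $\epsilon$.

**Step 1: the rank of $\Theta$.** Suppose the absolutely continuous part $\Theta_{ac}$ has rank two on a set of positive volume. The pointwise square $\Theta_{ac}^2$ is then a nonzero measure. It is finite, by Fatou's lemma applied to $\Theta_{ac}\wedge\Theta_\epsilon$. By (3.2) and (U), it is a multiple of $\mu$.

The round measures defined by the Hermitian forms $\Theta_{ac}(x)$ satisfy Lemma 4.3(b). This gives (β).

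Otherwise, by the rank-one theorem, $\Theta$ is directed by a measurable line field $\xi$. Almost every curve of any woven current dominated by $\Theta$ is then tangent to $\xi$ almost everywhere. We assume this from now on.

**Step 2: the case $\dim\mathcal V=1$.** The total space of the family maps dominantly to $\mathbb C^2$, and is étale outside a curve. Since $\sigma^*\mu$ charges no analytic curve, we can localize and apply $\sigma$. We obtain a ball $U\subset X_{\rm reg}$, a holomorphic line field $\zeta$, and a current $\Lambda_0\le\Theta$ made of pieces of the $\sigma(W)$ tangent to $\zeta$. This current charges no curve, and $\Lambda_0\wedge T=\rho_0\mu\ne0$.

By Lemma 4.1(b), at least $cq^{2n}$ branches $g:B\to U'\Subset U$ give currents $q^ng^*\Lambda_0\le\Theta$ of $T$-mass at least $c$. These currents are directed by the fields $g^*\zeta$.

Currents belonging to distinct fields are mutually singular. Indeed, each is carried by the set where its field equals $\xi$, and two distinct fields agree only on a proper analytic set. So the sum of one current for each field is at most $\Theta$.

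Since $\Theta\wedge T$ has finite mass, only finitely many fields occur as $n$ and $g$ vary. The pigeonhole principle and Lemma 4.2 give (α).

**Step 3: crossings when $\dim\mathcal V\ge2$.** Now $\mathcal V$ consists of graphs $w=P(z)$. Two independent tangent vectors to $\mathcal V$ are polynomials with nonzero Wronskian. Hence
$$(P,z)\mapsto(z,P(z),P'(z))$$
is generically a submersion.

It follows that an open set of pairs of curves cross transversally away from the finitely many base points of the family. This condition is constructible. So it holds for $\lambda'\otimes\lambda'$-almost every pair.

Away from the base points, define the *crossing measure*
$$\kappa_0=\iint\sum_{x\in W\pitchfork W'}\delta_{(x,T_xW)}\,d\lambda'(W')\,d\lambda'(W),$$
where the sum is over transverse intersections. The curves through a given point form a proper subvariety of $\mathcal V$. So for fixed $W$, the inner measure has no atoms. Consequently $\kappa_0$ has no mass over any analytic curve.

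Localizing and applying $\sigma$, we regard $\kappa_0\ne0$ as the crossing measure of a woven current $\Lambda_0\le\Theta$ on a ball in $X_{\rm reg}$.

**Step 4: a common bound for crossing measures.** Over the locus where $\theta$ is étale, push $\Theta\wedge\Theta_\epsilon$ forward by $x\mapsto(x,\xi(x))$. Let $\kappa_\infty$ be a vague limit. It is a finite measure.

Let $\int[W]\,d\lambda\le\Theta$ be any local woven current there, and let $\psi\ge0$ be a test function on $\mathbb P(TX)$. Tangency to $\xi$ gives
$$\int d\lambda(W)\int_W\psi(x,T_xW)\,\Theta_\epsilon\le\int\psi(x,\xi(x))\,\Theta\wedge\Theta_\epsilon.$$
Locally, $\Theta_\epsilon$ dominates an average of small perturbations of the same woven current. Transverse intersections persist under these perturbations. By Fatou's lemma, the crossing measure is at most $\kappa_\infty$.

**Step 5: an invariant crossing measure.** Consider the local biholomorphisms $\gamma$ satisfying $f^m\gamma=f^n$ for some $m,n$. Countably many of them represent all such germs.

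By (3.2), $q^{n-m}\gamma_*\Lambda_0\le\Theta$. Its crossing measure $q^{2(n-m)}(D\gamma)_*\kappa_0$ is therefore at most $\kappa_\infty$. Let $\hat\kappa$ be the least upper bound of all these measures.

The measure $\hat\kappa$ is finite and nonzero, and has no mass over any curve. Wherever $f$ is a local isomorphism, $Df$ transports it to $q^{-2}\hat\kappa$. By (U),
$$\hat\kappa=c\int m_x\,d\mu(x),\qquad Df_*m_x=m_{f(x)}.$$

The $m_x$ are almost surely not Dirac masses. Otherwise, by ergodicity, $\kappa_0$ would be carried by the graph of one line field. By symmetry in $W,W'$, both tangent lines at almost every crossing would equal this field. That contradicts transversality.

If the non-atomic part of $m_x$ is nonzero, normalize it and apply Lemma 4.3(b). This gives (β).

Otherwise, Lemma 4.3(a) gives an invariant web charged by $\hat\kappa$. By invariance, $\kappa_0$ charges it too. So for a positive measure set of $W$, a non-atomic measure on $W$ charges the points of tangency with the web. By analyticity, $\sigma(W)$ is tangent to the web. This gives (α). ∎

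**Proof of Theorem B.** Preperiodic curves are small and defined over $\overline K$. Taking images does not increase geometric genus. Apply Proposition 5.3 to the Galois orbits of all preperiodic curves satisfying the given genus bound. The existence of a web descends to $\overline K$ by the Lefschetz principle.

A periodic curve has geometric genus at most one, since it has an endomorphism of degree greater than one. ∎

## 6. Proof of Theorem A

Assume that $Z$ satisfies (1) or (4) and is not preperiodic. Take $\mathscr Z=\{f^n(Z):n\ge0\}$.

### Covers and fibrations

A *cover* consists of a normal surface $Y$, a finite surjection $\varpi:Y\to X$, and an endomorphism $h$ with $\varpi h=f^m\varpi$. It is polarized with multiplier $Q=q^m$. Rational data of this kind give a cover, by normalizing $X$ in the function field of $Y$.

An *invariant fibration* is a dominant rational map $\pi$ from $Y$ to a smooth projective curve, with $\pi h=\psi\pi$ for an endomorphism $\psi$ of that curve. Pullback by $h$ multiplies degrees of Weil divisors by $Q$. Hence
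$$\deg\psi=Q.\tag{6.1}$$

If $\pi$ is regular at $y$, it is regular at $h(y)$, because $h$ is finite and $Y$ is normal. For data over $\overline K$, we can therefore iterate the usual inequality $\hat h_\psi\circ\pi\le C\hat h+C$ on the domain of $\pi$. This gives
$$\hat h_\psi\circ\pi\le C\hat h.\tag{6.2}$$
So $\pi$ preserves preperiodic points and sequences with height tending to zero.

Moreover, $\pi$ is nonconstant on every curve $Z'$ above a member of $\mathscr Z$. Otherwise its value would be preperiodic by (6.2), and $Z'$ would have a finite orbit.

**Lemma 6.1.** *Suppose that, over $\mathbb C$, some cover is birational to an abelian surface or has two independent invariant fibrations. Then (2) holds.*

*Proof.* By the Lefschetz principle, such a cover also exists over $\overline K$.

Suppose first that it is birational to an abelian surface $A$. The induced map $\varphi$ of $A$ is étale of degree greater than one. The finite indeterminacy set $I$ of $\varpi:A\dashrightarrow X$ satisfies $\varphi^{-1}I\subset I$, so it is empty. The morphism $\varpi$ is finite, because $A$ has no curve of negative self-intersection.

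Thus $\varphi$ is polarized. Take a fixed point as origin. Its preperiodic points are then the torsion points, and its canonical height is a Néron–Tate height. By [Ra, Zh2], a curve above $Z$ is a torsion coset. This is (2).

Now suppose there are two fibrations. By (6.1), their bases have genus at most one. Dividing elliptic bases by $\pm1$ about a fixed point, we obtain an equivariant generically finite map to $(\mathbb P^1)^2$, with dynamics $(\psi_1,\psi_2)$.

A curve above $Z$ maps to a non-preperiodic curve that dominates both factors. By (6.2), this curve satisfies (1) or (4). By [GNY1, Thm. 1.1], this is possible only if each $\psi_i$ is conjugate to a power map, a Chebyshev map up to sign, or a Lattès map.

Lift the curve to the corresponding product of two one-dimensional groups. Each factor is $\mathbb G_m$ or an elliptic curve. The lift is a torsion coset, by Manin–Mumford and Bogomolov for semiabelian varieties [Hi, DP]. Hence the factors are isogenous. They cannot both be $\mathbb G_m$: the degrees of the $\psi_i$ are equal, so torsion cosets would be preperiodic. Thus the product is an abelian surface $A_0$.

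Take a periodic dominant component of the fibre product of $Y$ and $A_0$ over $(\mathbb P^1)^2$. Normalize $A_0$ in its function field. This gives a finite map $A\to A_0$ to which an iterate lifts as a polarized map $h$.

The ramification divisor $R$ of this map satisfies $R=R_h+h^*R$. Comparing degrees gives $R=0$. By purity, $A\to A_0$ is étale. So $A$ is an abelian surface, and the first case applies. ∎

**Lemma 6.2.** *If some cover over $\mathbb C$ preserves a foliation without a rational first integral, then (2) holds.*

*Proof.* We use Favre and Pereira's classification [FP, Thm. A and §4]. For a non-invertible rational surface map preserving such a foliation, it gives one of two alternatives:

- the map preserves a fibration and has degree one on its base;
- it lifts, through a dominant rational map, to an affine endomorphism of a connected commutative algebraic group $G$ of dimension two.

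The first is excluded by (6.1). So is the presence of an additive subgroup in $G$: either the map would have degree one, or the quotient fibration would have base degree $Q^2$.

If $G$ is an abelian surface, apply Lemma 6.1.

Suppose $G$ is an extension of an elliptic curve by $\mathbb G_m$. The induced isogeny $\alpha$ has degree $Q$, and the exponent on $\mathbb G_m$ is $\pm Q$. The extension class is killed by $\alpha^\vee\mp Q\ne0$, so it is torsion. Hence $G$ has a nontrivial character. This gives a second invariant fibration.

Finally suppose $G=\mathbb G_m^2$. For a character $\chi$, the degree of its polar divisor on the associated cover is
$$\tfrac12\sum_E|\operatorname{ord}_E\chi|\deg E.$$
This defines a polyhedral norm on the real character space. The matrix $M$ of the endomorphism multiplies this norm by $Q$. So $M/Q$ has finite order, and an iterate preserves both coordinate fibrations. In both of the last two cases, Lemma 6.1 applies. ∎

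### Proof that (1) or (4) implies (2)

Consider a cover with an invariant fibration over $\overline K$, and a curve $Z'$ above a member of $\mathscr Z$. Let $\mu_\psi$ be the canonical probability measure of the base map. By (6.2), one sequence of points on $Z'$ equidistributes for both canonical metrics. Thus, at almost every archimedean place,
$$\varpi^*T\wedge[Z']=c(Z')\,\pi^*\mu_\psi\wedge[Z'],\qquad
c(Z')=\frac{\varpi^*L\cdot Z'}{\deg(\pi|_{Z'})}.\tag{6.3}$$
By (6.1), $c(hZ')=c(Z')$.

There are only countably many such data. Choose $\tau$ so that (3.2) holds and all the identities (6.3) hold above $\tau$. Apply Proposition 5.3.

**Case (β).** Consider the surface of ordered pairs of distinct directions of the web. A periodic component gives a cover with two distinct invariant foliations. If one has no rational first integral, apply Lemma 6.2. Otherwise apply Lemma 6.1.

**Case (α).** Choose a component $\Sigma$ of the web tangent to uncountably many of the given curves. It is periodic, so it defines a cover $Y$ with an invariant tautological foliation. By Lemma 6.2, it suffices to show that this foliation has no rational first integral.

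Suppose it is a fibration $\pi$. The components of the fibres over the infinitely many periodic points of $\psi$ project to preperiodic curves of $X$. These curves are defined over $\overline K$, and their tangent lifts are dense in $\Sigma$. Hence $\Sigma$ and the fibration are defined over $\overline K$. So (6.3) applies.

Over a dense open subset of $X$, the map $h$ sends fibres of $\varpi$ bijectively to fibres, because it is induced by $Df^m$. For large $n$, every curve above $f^{n+m}(Z)$ is therefore the image of a curve above $f^n(Z)$. It follows that the constants $c(Z')$ take only finitely many values.

Choose one of our limit curves $W$ and a point in the support of $\sigma^*T\wedge[W]$. There are uncountably many choices of $W$, and this measure has no atoms. So we may assume that, near the chosen point:

- $\sigma$ is biholomorphic and $\varpi$ is étale;
- a holomorphic local branch $\pi_1$ of $\pi$ is constant on $\sigma(W)$;
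- a positive multiple of $[\sigma(W)]$ is a limit of effective divisors $F$ supported on curves of $\mathscr Z$.

By (6.3), these divisors satisfy
$$T\wedge[F]\le C\,\pi_1^*\mu_\psi\wedge[F].$$
Both $T$ and $\pi_1^*\mu_\psi$ have continuous potentials, so the inequality passes to the limit. The right side becomes zero, since $\pi_1$ is constant on $\sigma(W)$. The left side is nonzero. This contradiction proves (2).

### The remaining implications

Assume (2). If $Z$ is preperiodic, (3) is immediate. Otherwise, $\varphi\times\varphi$ maps components of $A\times_XA$ to components. Each component is thus preperiodic and has dense torsion points. By [Ra], each is a torsion coset.

Choose $N>1$ congruent to $1$ modulo a sufficiently divisible integer. Then $[N]$ preserves the equivalence relation $A\times_XA$. Since $X$ is normal, $[N]$ descends to an endomorphism $\Psi$ of $X$. It commutes with $f^m$, and $Z$ is $\Psi$-preperiodic.

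The antisymmetric part of $\varpi^*L$ is killed by the isogeny $\varphi^\vee-q^m$, so it is torsion. The kernel of $\varpi^*$ on Picard groups is also torsion. Therefore a power of $L$ polarizes $\Psi$. This proves (3).

Assume (3), with $\Psi$ commuting with $f^m$. For $a>b$, the set $\{\Psi^a=\Psi^b\}$ is finite and stable under $f^m$. So every $\Psi$-preperiodic point is $f$-preperiodic. Such points are dense in $Z$ by [Fa]. This proves (1).

Finally, (1) implies (4) over $\overline{\mathbb Q}$. ∎
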